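# Central limit theorem for KPZ growth with a general non-linearity in supercritical dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider interfaces over $\mathbb Z^d$, $d\ge3$, that grow by a monotone local rule and are driven by weak Gaussian noise. The theory of Kardar, Parisi and Zhang predicts that such interfaces stay flat and have Gaussian fluctuations. Earlier proofs rely on the Cole–Hopf transform or on an explicit invariant measure. We prove the prediction for a general class of smooth rules, without convexity or symmetry. The height has bounded variance, and its fluctuations converge to the Edwards–Wilkinson equation with renormalised coefficients. The proof builds on the combination of comparison principles and Gaussian functional inequalities used by Castillo–Dunlap and Piernot–Ying for the Allen–Cahn equation. Here the Malliavin derivative is not dominated by a heat kernel, and we obtain its decay by an induction on scales.

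## 1 Introduction

This article concerns the large-scale fluctuations of the growing interface
$$h(t,x)=\phi\big((h(t-1,x+e))_{e\in\mathcal N}\big)+\beta\xi(t,x),\qquad h(0,\cdot)=0,\tag{1.1}$$
where $t\in\mathbb N$, $x\in\mathbb Z^d$ and $d\ge3$. Here $\mathcal N=\{0,\pm e_1,\dots,\pm e_d\}$, $\beta>0$, and the $\xi(t,x)$ are independent standard Gaussian variables. We assume that the rule $\phi:\mathbb R^{\mathcal N}\to\mathbb R$ is $C^2$ and that, for some $\lambda\ge1$,
$$\phi(u+z\mathbf 1)=\phi(u)+z,\qquad p_e:=\partial_e\phi>0,\qquad|\partial_e\partial_{e'}\phi|\le\lambda p_ep_{e'}\quad(e\ne e').\tag{1.2}$$
The first two conditions say that the growth ignores the absolute height and preserves order. The third holds whenever the $p_e$ are bounded away from zero and the Hessian is bounded.

The basic example is the lattice KPZ equation
$$h(t,x)-h(t-1,x)=\nu\Delta h(t-1,x)+F(\nabla h(t-1,x))+\beta\xi(t,x),\tag{1.3}$$
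where $\nabla$ is the centred discrete gradient, $0<\nu<1/(2d)$, $\sup|\partial_iF|<2\nu$, and $D^2F$ is bounded. The matrix $D^2F(0)$ is arbitrary, so the anisotropic case [22] is included.

Under the rescaling $h\mapsto N^{d/2-1}h(N^2t,Nx)$, which preserves the linear equation, the quadratic part of $F$ is multiplied by $N^{1-d/2}$. This led to the prediction [13] of a weak-coupling phase in $d\ge3$: for small noise, the large-scale fluctuations should be those of the linear Edwards–Wilkinson equation, whatever the growth rule.

The prediction is known for the directed polymer, $\phi(u)=\log\sum_e\pi_ee^{u_e}$, and for its continuum version. For these models $e^h$ solves a linear equation. Diffusivity of the polymer goes back to [12, 2]. The Gaussian limit was proved for small noise in [15, 10], and in the whole $L^2$ regime in [14, 9]. Other results start from an explicit invariant measure, as for the stochastic Burgers equation [5]. For general monotone rules, Chatterjee [8] studied the scaling limit without noise and, with noise, gave a general variance bound that is linear in $t$. To our knowledge, even boundedness of the variance was open for (1.3) with a general $F$.

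Our starting point is the work of Piernot and Ying [19] on the Allen–Cahn equation with supercritical random data, which builds on Castillo and Dunlap [7]. They control the dependence of the solution on the noise by a comparison principle and insert this into Gaussian functional inequalities. The limit then comes from a central limit theorem for a stationary field. We follow the same plan. In their setting, the sign of the non-linearity bounds the Malliavin derivative by the heat kernel. For (1.1), the derivative is the transition probability of a walk whose environment is generated by the solution, and the main task is to prove that this walk spreads out.

### 1.1 Main results

Given $c\in\mathbb R^d$, a Schwartz function $\varphi$ and $\tau=t/N^2$, define
$$\mathcal H_N(\tau,\varphi)=N^{-1-d/2}\sum_{x\in\mathbb Z^d}\varphi\Big(\frac{x+ct}{N}\Big)\big(h(t,x)-\mathbf Eh(t,x)\big),$$
and interpolate linearly in $\tau$. We extend the noise to $t\in\mathbb Z$ and write $h_s$ for the solution started from $0$ at time $s$.

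**Theorem 1.1.** *Let $d\ge3$ and let $\phi$ satisfy (1.2). There is $\beta_0>0$ such that the following holds for $0<\beta\le\beta_0$. There are $c\in\mathbb R^d$, a positive definite matrix $A$ and $\sigma\in[\beta,\infty)$ such that $\mathcal H_N$ converges in law in $C([0,\infty),\mathcal S'(\mathbb R^d))$ to the solution of*
$$\partial_\tau\mathcal U=\tfrac12\nabla\cdot A\nabla\mathcal U+\sigma\mathcal W,\qquad\mathcal U(0)=0,$$
*where $\mathcal W$ is space-time white noise. In addition, with $C,\kappa>0$ depending only on $d$ and $\phi$:*

*(i) $\sup_t\operatorname{Var}h(t,x)\le C\beta^2$. For some $v\in\mathbb R$, the field $h_s(t,x)-v(t-s)$ converges as $s\to-\infty$, almost surely and in $L^2$, to a space-time stationary field.*

*(ii) Let $\Gamma_n$ be the centred Gaussian density with covariance $nA$. There are random variables $m^0(r,y)\ge0$, with mean one and bounded in $L^2$, such that for all $r,n\ge1$ and $y\in\mathbb Z^d$,*
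$$\sum_x\Big\|\frac1\beta\frac{\partial h(r+n,x)}{\partial\xi(r,y)}-m^0(r,y)\,\Gamma_n(y-x-nc)\Big\|_{L^2}\le Cn^{-\kappa}.$$

**Remark 1.2.** The noise strength is fixed as $N\to\infty$. Item (ii) extends the local limit theorem for polymers [20]. Some smallness of $\beta$ is needed, since the polymer localises at strong disorder [6]. Tilted initial data $h(0,x)=\rho\cdot x$ are covered by applying the theorem to $u\mapsto\phi((u_e+\rho\cdot e)_e)$, which also satisfies (1.2).

We use the finite propagation speed of (1.1) throughout, and we do not treat continuum equations.

### 1.2 Notations and conventions

Times are integers, and $|x|$ is the $\ell^1$ norm of $x\in\mathbb R^d$. We write $\operatorname{osc}w=\sup w-\inf w$. For a kernel $R$ on $\mathbb Z^d$, set
$$R\psi(x)=\sum_yR(x,y)\psi(y),\qquad\|R\|=\sup_x\sum_y|R(x,y)|,\qquad\hat R(x,\omega)=\sum_yR(x,y)e^{i\omega\cdot(y-x)}.$$
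A probability measure $Q$ is identified with the kernel $Q(y-x)$.

Constants $C$ depend only on $d$, $\phi$ and, in Section 4.3, the test functions and the time horizon. Given a large parameter $T$, the symbol $T^{o(1)}$ denotes a factor at most $C(\log T)^C$. A quantity is *negligible* if it is $O(T^{-j})$ for every $j$. We take $\beta\le1$ and fix the exponents
$$\gamma=\tfrac1{500},\quad\alpha=\tfrac\gamma2,\quad a=\tfrac\gamma{20},\quad B=\tfrac2a,\quad b=\tfrac\alpha{4d},\quad\delta=\tfrac b{16d},\quad\kappa=\tfrac b5,\quad q=\tfrac2\kappa.$$

## 2 Outline of the proof

### 2.1 Heuristics behind the convergence

By (1.2), $\sum_ep_e=1$. Any solution $u$ of the recursion in (1.1) therefore defines Markov kernels
$$P_{t,t-1}(x,x+e)=p_e\big((u(t-1,x+e'))_{e'\in\mathcal N}\big),\qquad P_{t,r}=P_{t,t-1}\cdots P_{r+1,r}.$$
For $u=h_s$ we write $P^s_{t,r}$, and call $t-r$ the *length* and $r-s$ the *age* of this kernel. With $D_{r,y}=\partial/\partial\xi(r,y)$, the chain rule gives
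$$D_{r,y}h_s(t,x)=\beta P^s_{t,r}(x,y),\qquad s<r\le t.\tag{2.1}$$

Suppose that kernels of length $n$ have entries of order $n^{-d/2}$. Then the noise more than $n$ steps in the past contributes about $n^{1-d/2}$ to the variance, so the solution forgets its past. The kernels then self-average, and their products become closer to Gaussian. This gives back the assumed decay at a larger scale. We turn this circle into an induction from time $T$ to time $T^{1+a}$.

### 2.2 Rare large fluctuations

A bump of height $H$ can survive for a time exponential in $H$, so the induction must carry exponential moments of the height. Such bumps play the role of the traps in the renormalisation of random walks in random environment [4, 21].

We avoid analysing them directly. By Gaussian concentration, the noise is, with overwhelming probability, within Euclidean distance $(\log T)^2$ of a noise that has no bad region. At most times, the effect of such a perturbation lies below its running maximum by a multiple of $\log T$, unless it is already of order one. Restarting the solution at those times gains a large power of $T$ in the exponential moment.

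Concentration around a set of environments with small overlap is a device of Talagrand, used for polymers in [6]. Measuring kernels both in a weak norm and in total variation is an idea from [3].

### 2.3 Main tools

The Cole–Hopf transform does not linearise (1.1), but it linearises a pair of inequalities. This is a discrete form of a classical device for equations with quadratic growth in the gradient.

**Proposition 2.1.** *Let $u,u'$ solve the recursion with noises $\xi,\xi'$. Put $w=u'-u$ and $f=\beta(\xi'-\xi)$, and let $P$ be the kernels of $u$. Then, for both signs,*
$$e^{\pm\lambda(w(t)-f(t))}\le P_{t,t-1}e^{\pm\lambda w(t-1)}.$$

*Proof.* The rows of $D^2\phi$ sum to zero, so
$$|D^2\phi(y,y)|=\tfrac12\Big|\sum_{e\ne e'}\partial_e\partial_{e'}\phi\,(y_e-y_{e'})^2\Big|\le\lambda\operatorname{Var}_p(y).$$
For $\mu=\pm\lambda$, let $\Psi(z)=\exp(\mu\phi(\mu^{-1}\log z))$ on $(0,\infty)^{\mathcal N}$. Its Hessian in the direction $(z_ey_e)_e$ is $\Psi\cdot(\mu^{-1}D^2\phi(y,y)-\operatorname{Var}_p(y))\le0$. Thus $\Psi$ is concave and homogeneous of degree one, which gives $\Psi(z')\le\nabla\Psi(z)\cdot z'=\Psi(z)\sum_ep_ez_e'/z_e$. Take $z=e^{\mu u}$ and $z'=e^{\mu u'}$. ∎

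**Corollary 2.2.** *Suppose that $\xi=\xi'$. Let $P'$ be the kernels of $u'$ and $\eta=\operatorname{osc}w(r)$. For $t\ge r$ we have the maximum principle $\inf w(r)\le w(t)\le\sup w(r)$, and*
$$\|w(t)-P_{t,r}w(r)\|_\infty\le\lambda\eta^2/8,\tag{2.2}$$
$$\|P'_{t,r}-P_{t,r}\|\le2\lambda\eta.\tag{2.3}$$
*At a given point $x$, only the values of $w(r)$ within distance $t-r$ of $x$ matter.*

*Proof.* Iterating Proposition 2.1 gives $e^{\pm\lambda w(t)}\le P_{t,r}e^{\pm\lambda w(r)}$. This implies the maximum principle and, by Hoeffding's lemma, (2.2). For (2.3), take $|\psi|\le1$ and let $u''$ start from $u'(r)+\eta\psi$ at time $r$. Applying (2.2) to the pairs $(u,u'')$, $(u,u')$ and $(u',u'')$ yields $\eta|P'_{t,r}\psi-P_{t,r}\psi|\le(9+1+4)\lambda\eta^2/8$. ∎

## 3 Preliminaries

### 3.1 The Gaussian setting

We use two standard inequalities, for which see [18] and [16] respectively.

**Proposition 3.1.** *For $j\ge2$ and $F\in\mathbb D^{1,j}$, one has $\|F-\mathbf EF\|_{L^j}\le C_j\|DF\|_{L^j(\Omega;\ell^2)}$, with $C_2=1$. For a finite-dimensional standard Gaussian vector $\xi$ and a Borel set $\mathcal A$,*
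$$\mathbf P(\xi\in\mathcal A)\,\mathbf P(\operatorname{dist}(\xi,\mathcal A)\ge R)\le e^{-R^2/4}.\tag{3.1}$$

**Lemma 3.2.** *Let $\mathcal A,\mathcal O$ be Borel sets with $\mathbf P(\mathcal A)\ge3/4$. Suppose that $|\Theta(\xi)-\Theta(\xi')|\le\eta$ whenever $\xi\in\mathcal A$, $\xi'\in\mathcal O$ and $\|\xi-\xi'\|_2\le R$. Then $\Theta$ is within $\eta$ of its median outside an event of probability $\mathbf P(\mathcal O^c)+8e^{-R^2/4}$.*

*Proof.* Apply (3.1) to the parts of $\mathcal A$ where $\Theta$ is at most, and at least, its median. Each has probability at least $1/4$. ∎

Let $\mathsf N=D^*D$ be the number operator, and let $\mathcal R=D^*(1+\mathsf N)^{-1}$. The chaos expansion shows that $\mathcal R:L^2(\Omega;\ell^2)\to L^2(\Omega)$ is a contraction, that it raises the order of each chaos by one, and that
$$\mathcal RDF=F-\mathbf EF.\tag{3.2}$$

### 3.2 Estimates on perturbations of the noise

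Let $u,u'$ be the solutions started from $0$ at time $s$ with noises $\xi,\xi'$. In the notation of Section 2.3, set
$$W(t)=\max_{s\le r\le t}\|w(r)\|_\infty,\qquad\varepsilon(t)=\lambda e^{\lambda W(t)}\Big\|\sum_{s<r\le t}P_{t,r}|f(r)|\Big\|_\infty.$$
The sum involves only the kernels of the unperturbed solution $u$.

**Lemma 3.3.** *For $s\le r\le t$, we have $e^{\lambda\|w(t)\|_\infty}\le1+\varepsilon(t)$ and $\|P'_{t,r}-P_{t,r}\|\le6\sqrt{\varepsilon(t)}$.*

*Proof.* Let $Z=e^{\pm\lambda w}$. Since $1-e^{-y}\le|y|$, Proposition 2.1 gives
$$Z(j)\le P_{j,j-1}Z(j-1)+\lambda e^{\lambda W(t)}|f(j)|,\qquad s<j\le t.$$
Iterating from $Z(s)=1$ proves the first bound.

For the second, we may assume $0<\varepsilon:=\varepsilon(t)\le1$. Put $\eta=\sqrt\varepsilon/\lambda$ and take $|\psi|\le1$. Let $u''$ be obtained from $u'$ by adding $\eta\psi$ at time $r$, and let $w''=u''-u$. By the maximum principle, $|w''|\le W(t)+1/\lambda$ up to time $t$. The same iteration therefore gives
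$$e^{\pm\lambda w''(t)}\le P_{t,r}e^{\pm\lambda\eta\psi}+3\varepsilon\le1\pm\lambda\eta P_{t,r}\psi+4\varepsilon.$$
Hence $|w''(t)-\eta P_{t,r}\psi|\le4\varepsilon/\lambda$. Also $|w(t)|\le\varepsilon/\lambda$, and (2.2) gives $|w''(t)-w(t)-\eta P'_{t,r}\psi|\le\varepsilon/(2\lambda)$. Add the three bounds and divide by $\eta$. ∎

**Lemma 3.4.** *Let $T$ be large. Let $\xi,\xi'$ be noises on a time interval of length at most $T^{3/2}$, periodic in space with period $\lceil T^2\rceil$. Assume that $\|\xi-\xi'\|_2\le(\log T)^2$, with the norm taken over one period. Then any set of at least $T^{1/4}$ consecutive times contains a time $t$ such that*
$$\varepsilon(t)\le T^{-1/150}e^{\lambda W(t)}$$
*for every starting time $s\le t$ for which*
$$P_{t,r}(x,y)\le(t-r)^{-5/4}\quad\text{whenever }t-r\ge T^{1/16}.\tag{3.3}$$

*Proof.* By Cauchy–Schwarz, the average of $\sum_{0\le j<T^{1/16}}\|f(t-j)\|_\infty$ over the given times is at most $2T^{1/16-1/8}\|f\|_2$. Choose $t$ at which this sum is at most its average. Each $P_{t,r}(x,\cdot)$ is a probability measure supported in one period. By (3.3) and Cauchy–Schwarz, the terms with $t-r\ge T^{1/16}$ thus contribute at most
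$$\Big(\sum_{j\ge T^{1/16}}j^{-5/4}\Big)^{1/2}\|f\|_2\le CT^{-1/128}\|f\|_2.\qquad∎$$

### 3.3 Estimates on nearly Gaussian chains

Let $c^0$ and $A^0$ be the mean and covariance of the step distribution $(p_e(0))_e$. Then $|c^0|<1$ and $A^0$ is positive definite. We call a family $(c_n,A_n)$ *admissible* if, for $j\le n$,
$$\tfrac12A^0\le A_n\le2A^0,\qquad|c_n|\le\tfrac12(1+|c^0|),\qquad\sqrt j\,|c_j-c_n|+|A_j-A_n|\le2j^{-\alpha/2}.$$

Let $Q_n^{c,A}$ be the probability measure on $\{y\in\mathbb Z^d:|y|\le n\}$ proportional to the Gaussian density with mean $nc$ and covariance $nA$, with $Q_0^{c,A}$ the point mass at $0$. By Poisson summation, its moments and its Fourier transform on $[-\pi,\pi]^d$ are those of the Gaussian, up to errors exponentially small in $n$. The semigroup property holds with the same accuracy. We write $Q_n=Q_n^{c_n,A_n}$.

The next lemma is deterministic and is proved in Appendix B.

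**Lemma 3.5.** *Let $T$ be large and $(c_n,A_n)$ admissible. Consider a time-inhomogeneous Markov chain with steps in $\mathcal N$, all of whose kernels $P$ of length $n\in[T^\delta,T]$ satisfy*
$$\sup_{x,\omega}|\hat P(x,\omega)-\hat Q_n(\omega)|\le2n^{-\alpha},\qquad\|P-Q_n\|\le\tfrac12.\tag{3.4}$$
*Then each kernel $P=P_{r+n,r}$ of the chain has the following properties.*

*(a) If $T^{2\delta}\le n\le T$, then $P(x,\cdot)$ has negligible mass outside the ball with centre $x+nc_n$ and radius $\sqrt n(\log T)^2$.*

*(b) If $n\ge1$, then $P(x,y)\le T^{2d\delta}(n\wedge T)^{-d/2}$.*

*(c) If $T^{2\delta}\le n\le n'\le T$, then $\|(P-Q_n)Q_{n'}\|\le T^{o(1)}n^{-\alpha}$.*

*(d) If $n\ge T^{0.96}$ and $|x-x'|\le T^{1/4}$, then $\|P(x,\cdot)-P(x',\cdot)\|_1\le T^{-1/5}$.*

*(e) If $n=T$ and $T^{1-2b}\le n'\le T^{1-b}$, then*
$$\Big|P(x,y)-Q_n(y-x)\sum_zP_{r+n',r}(z,y)\Big|\le T^{-d/2-b/4}.$$

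*For $n\le T$, the conclusions at $x$ use (3.4) only at points within distance $10T$ of $x$.*

## 4 Proof of Theorem 1.1

### 4.1 The induction on scales

We choose large constants $M$, $K$, $T_0$ in this order, and then a small $\beta_0$. Starting from $K_0=2K$ and $\theta^0=1/8$, set
$$T_{k+1}=T_k^{1+a},\qquad K_{k+1}=K_k\Big(1-\frac1{\log T_k}\Big),\qquad\theta^{k+1}=\theta^k+T_k^{-\alpha/2}.$$
For large $T_0$ we have $K_k\ge K$ and $\theta^k\le1/4$ for all $k$.

Let $J_0=[T_0^\delta,T_0]$ and $J_k=(T_{k-1},T_k]$. We shall construct deterministic parameters $(v^k,c^k,A^k)$, with $v^0=\phi(0)$. For $n\in J_k$ we write $(v_n,c_n,A_n,\theta_n)=(v^k,c^k,A^k,\theta^k)$. Let $\mathcal E_n$ be the event that, for all $n\le s\le2n$,
$$|h_{-s}(0,0)-h_{-n}(0,0)-v_n(s-n)|\le n^{-\gamma},\tag{E1}$$
$$\sup_\omega|\hat P^{-s}_{0,-n}(0,\omega)-\hat Q_n(\omega)|\le n^{-\alpha},\tag{E2}$$
$$\|P^{-s}_{0,-n}(0,\cdot)-Q_n\|_1\le\theta_n.\tag{E3}$$

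**Proposition 4.1.** *For $\beta\le\beta_0$, the parameters can be chosen so that, for all $k\ge0$,*
$$T_k|v^{k+1}-v^k|+\sqrt{T_k}\,|c^{k+1}-c^k|+|A^{k+1}-A^k|\le T_k^{-\alpha/2},\tag{4.1}$$
$$\mathbf P(\mathcal E_n^c)\le n^{-M}\qquad(n\in J_k),\tag{4.2}$$
$$\mathbf E\exp\big(K_k|h(t,0)-v^kt|\big)\le T_k^B\qquad(0\le t\le T_k).\tag{4.3}$$

For large $T_0$, (4.1) makes $(c_n,A_n)$ admissible.

*Proof.* When $\beta=0$, the solution is flat and the kernels are the convolution powers of $p(0)$. The classical local limit theorem [1, §22] gives $\|p(0)^{*n}-Q_n\|_1\le Cn^{-1/2}$. So (E1)–(E3) hold strictly for $n\in J_0$. Moreover,
$$|h(t,0)-v^0t|\le\beta\sum_{r=1}^t\max_{|y|\le t}|\xi(r,y)|.\tag{4.4}$$
By continuity and dominated convergence, (4.2) and (4.3) hold for $k=0$ if $\beta_0$ is small.

Suppose now that the construction is complete up to index $k$. Write
$$T=T_k,\qquad I=[-2T^{1+a},0],\qquad S=\lfloor T^{1-a/2}\rfloor,$$
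and note that $[S,T]\subset J_k$. Subtracting a constant from $\phi$, we assume that $v^k=0$.

We also replace the noise by a spatially periodic one with period $\lceil T^2\rceil$, restricted to the times $[-3T^{1+a},0]$. Information travels at speed one, so this does not change the laws in (4.2) and (4.3) up to index $k+1$. The Gaussian space is now finite-dimensional, and a supremum over space ranges over $\lceil T^2\rceil^d$ points.

**Step 1: a set of good noises.** Let $\mathcal G$ be the event that, for all $n\in[T^\delta,T]$, the translates of $\mathcal E_n$ to all points of $I\times\mathbb Z^d$ hold. For large $M$, a union bound gives $\mathbf P(\mathcal G^c)\le T^{-10}$.

We claim that on $\mathcal G$, for $s,r\in I$ and $n\in[T^\delta,T]$ with $r-s\ge n$,
$$\operatorname{osc}\big(h_s(r)-h_{r-n}(r)\big)\le n^{-0.9\gamma}.\tag{4.5}$$
To see this, use (E1) to double the age repeatedly until it exceeds $T$. Then increase it by at most $\lfloor T\rfloor$ at a time, using (E1) at an earlier time together with the maximum principle. The errors sum to at most $Cn^{-\gamma}+CT^{a-\gamma}$, which proves (4.5).

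By (4.5) and (2.3), a kernel of length $n$ and age at least $n$ is within $2\lambda n^{-0.9\gamma}$ of the corresponding kernel of age $n$. Therefore every chain $P^s$, $s\in I$, satisfies (3.4) on $\mathcal G$. By Lemma 3.5(b), and since $d\ge3$, it also satisfies (3.3).

**Step 2: exponential moments.** We prove that
$$\mathbf E\exp\big(K_{k+1}|h_{-t}(0,0)|\big)\le T^{B+3/2},\qquad0\le t\le2T^{1+a}.\tag{4.6}$$

Let $U=\lfloor T/3\rfloor$ and $Y_{s,r}=\max_{s\le j\le r}\|h_s(j)\|_\infty$. Put $B'=B+2d+2$ and $H=(B'+1)(\log T)/K_k$. By (4.3),
$$\mathbf Ee^{K_kY_{s,s+3U}}\le T^{B'},\qquad\mathbf P(Y_{s,s+3U}>H)\le T^{-1}.\tag{4.7}$$
For $s\in I$ with $s+3U\le0$, let $r(s)$ be the first $r\in[s+2U,s+3U)$ such that
$$\|h_s(r)\|_\infty\le\max\Big(H+1,\;Y_{s,r}-\frac{\log T}{200\lambda}\Big).\tag{4.8}$$
Set $r(s)=s+3U$ if there is no such $r$.

Suppose that the noise is within distance $(\log T)^2$ of a point of $\mathcal G\cap\{Y_{s,s+3U}\le H\}$. Apply Lemmas 3.3 and 3.4 with that point as the unperturbed noise. Since $W(r)\le Y_{s,r}+H$, we find $r\in[s+2U,s+3U)$ with
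$$\|h_s(r)\|_\infty\le H+1+\Big(Y_{s,r}+H-\frac{\log T}{150\lambda}\Big)_+.$$
For large $K$ and $T_0$, this implies (4.8). Hence, by (3.1),
$$\mathbf P(r(s)=s+3U)\le2e^{-(\log T)^4/4}.\tag{4.9}$$

Call $s$ *good* if $\|h_s(s+2U)-h_{s+U}(s+2U)\|_\infty\le U^{-\gamma}$, and *bad* otherwise. By (E1), $\mathbf P(s\text{ is bad})\le T^{2d+1}U^{-M}$. Define
$$X_{s,r}=e^{K_{k+1}\|h_s(r)\|_\infty}\mathbf 1\{s\text{ is bad},\ r(s)=r\}.$$
This variable depends only on the noise at times in $(s,r]$. If $r<s+3U$, then (4.7) and (4.8) give
$$\mathbf EX_{s,r}\le e^{2K}T^{B'+2d+2}U^{-M}+T^{B'-K/(200\lambda)}.$$
If $r=s+3U$, then Hölder's inequality and (4.9) give
$$\mathbf EX_{s,r}\le T^{B'}\big(2e^{-(\log T)^4/4}\big)^{1/\log T}.$$
Since $B'$ depends only on $d$, we can choose $M$, $K$ and $T_0$ so that $\mathbf EX_{s,r}\le T^{-4}$ in both cases.

Now start at $s=-t$. As long as $s+3U\le0$, move to $s+U$ if $s$ is good and to $r(s)$ if $s$ is bad. Let $s_*$ be the final position. By the maximum principle, a good move changes $h_s(0,0)$ by at most $U^{-\gamma}$, and a bad move changes it by at most $\|h_s(r(s))\|_\infty$. There are at most $7T^a$ moves, so the good ones contribute at most $1$ in total. Consequently,
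$$e^{K_{k+1}|h_{-t}(0,0)|}\le e^{2K}\sum_{-3U<s_*\le0}e^{K_{k+1}|h_{s_*}(0,0)|}\sum_{\mathcal I}\prod_{(s,r]\in\mathcal I}X_{s,r},$$
where $\mathcal I$ ranges over families of disjoint subintervals of $(-t,s_*]$ with lengths in $[2U,3U]$.

The factors in each term are independent. There are at most $T^3$ possible intervals, so the expectation is at most $e^{2K}T^{B+1}(1+T^{-4})^{T^3}$. This proves (4.6).

**Step 3: concentration.** Let $\mathcal O$ be the event that $\|h_s(t)\|_\infty\le(\log T)/(1200\lambda)$ for all $s\le t$ in $I$. By (4.6), $\mathbf P(\mathcal O^c)\le T^{-3M}$ if $K$ is large.

Take $\xi\in\mathcal G\cap\mathcal O$ and $\xi'\in\mathcal O$ with $\|\xi-\xi'\|_2\le(\log T)^2$. Then $e^{\lambda W}\le T^{1/600}$. Lemma 3.4 provides $t_*\in[-T^{1/4},0]$ such that $\varepsilon(t_*)\le T^{-1/200}$ for every earlier starting time in $I$.

First let $S\le n\le s\le2T^{1+a}$. For either noise, the row $P^{-s}_{0,-n}(0,\cdot)$ is a convex combination of the rows $P^{-s}_{t_*,-n}(x,\cdot)$ with $|x|\le T^{1/4}$. Changing the noise moves each of these rows by at most $6T^{-1/400}$ in $\ell^1$, by Lemma 3.3. For the noise $\xi$, all of them are within $T^{-1/5}$ of the row at $x=0$, by Lemma 3.5(d). Thus $P^{-s}_{0,-n}(0,\cdot)$ moves by at most $7T^{-1/400}$.

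Next let $T\le n\le s\le2T^{1+a}$, $\zeta=h_{-s}-h_{-n}$ and $r=-\lfloor T/2\rfloor$. For the noise $\xi$, (4.5) gives $\operatorname{osc}\zeta(r)\le CT^{-0.9\gamma}$. By (2.2) and Lemma 3.5(d), the oscillation of $\zeta(t_*)$ on $\{|x|\le T^{1/4}\}$ is then at most $CT^{-1.8\gamma}$. Changing the noise moves $\zeta(t_*)$ by at most $2T^{-1/200}$. By the local maximum principle, $\zeta(0,0)$ moves by at most $T^{-1.5\gamma}$.

Lemma 3.2 now gives two statements for these ranges of $n$ and $s$. Each holds, for a fixed random variable, with probability at least $1-T^{-2M}$.

**(C1)** Any real function of $P^{-s}_{0,-n}(0,\cdot)$ that is $1$-Lipschitz in $\ell^1$ is within $7T^{-1/400}$ of its median.

**(C2)** The variable $h_{-s}(0,0)-h_{-n}(0,0)$ is within $T^{-1.5\gamma}$ of its median, which we denote by $\mu(s,n)$.

It remains to identify the medians.

**Step 4: the new velocity.** With positive probability, (C2) holds for all its pairs $(s,n)$ and at all points of $I\times\mathbb Z^d$ at once. Telescoping and the maximum principle therefore give
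$$\mu(s,n)+\mu(n,n')=\mu(s,n')+O(T^{-1.5\gamma}),\qquad\mu(s+i,n+i)=\mu(s,n)+O(T^{-1.5\gamma}).$$
So $g(i)=\mu(\lceil T\rceil+i,\lceil T\rceil)$, defined on an interval $\{0,\dots,L\}$, satisfies $|g(i+j)-g(i)-g(j)|\le\eta$ with $\eta=CT^{-1.5\gamma}$.

Set $v^{k+1}=g(L)/L$ and $\tilde g(i)=g(i)-v^{k+1}i$. For $i\le L/2$ we have $2|\tilde g(i)|\le\|\tilde g\|_\infty+\eta$. For $i>L/2$ we have $|\tilde g(i)|\le|\tilde g(L-i)|+\eta$. Hence $\|\tilde g\|_\infty\le3\eta$, and
$$\mu(s,n)=v^{k+1}(s-n)+O(T^{-1.5\gamma}).$$
Thus (C2) implies (E1) for $n\in J_{k+1}$.

At scale $\lfloor T\rfloor$, (E1) and the maximum principle show that $|g(\lfloor T\rfloor)|\le CT^{-\gamma}$. So $T|v^{k+1}|\le CT^{-\gamma}$, as needed for (4.1). Together with (4.6) and $aB=2$, this gives (4.3) at index $k+1$.

**Step 5: the new drift and covariance.** Fix $n\in J_{k+1}$ and $n\le s\le2n$. Write $n=jS+n'$ with $S\le n'<2S$, so that $C^{-1}T^{a/2}\le j\le CT^{3a/2}$. Factorise
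$$P:=P^{-s}_{0,-n}=P_1\cdots P_jP_*,$$
where each $P_i$ has length $S$ and age at least $S$, and $P_*$ has length $n'$. Define the probability measures
$$G=\mathbf EP^{-2S}_{0,-S}(0,\cdot),\qquad G_*=\mathbf EP_*(0,\cdot).$$
Let $Sc^{k+1}$ and $SA^{k+1}$ be the mean and covariance of $G$, and put $Q'_i=Q_i^{c^{k+1},A^{k+1}}$.

Step 1 gives $\|\hat G-\hat Q_S\|_\infty\le3S^{-\alpha}$. It also shows that $G$ has mass at most $2T^{-10}$ outside the ball with centre $Sc^k$ and radius $\sqrt S(\log T)^2$. Recall Bernstein's inequality: a signed measure $\varrho$ supported in $\{|y|\le R\}$ satisfies $\|\nabla^l\hat\varrho\|_\infty\le CR^l\|\hat\varrho\|_\infty$. Apply it to the restriction of $G-Q_S$ to this ball. After centring at $Sc^k$, the derivatives of $\hat G-\hat Q_S$ of order $l\le3$ are at most $T^{o(1)}S^{l/2-\alpha}$. In particular,
$$\sqrt S\,|c^{k+1}-c^k|+|A^{k+1}-A^k|\le T^{o(1)}S^{-\alpha},\tag{4.10}$$
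which completes (4.1).

By (4.10), the same derivative bounds hold for $G-Q'_S$. The same argument gives them for $G_*-Q'_{n'}$. The first two moments of $G$ and $Q'_S$ agree up to negligible errors. For $\omega\in[-\pi,\pi]^d$ and $z=\min(1,\sqrt S|\omega|)$, we therefore have, up to negligible errors,
$$|\hat G-\hat Q'_S|\le T^{o(1)}S^{-\alpha}z^3,\qquad|\hat G_*-\hat Q'_{n'}|\le T^{o(1)}S^{-\alpha}z,\qquad|\hat G|,|\hat Q'_S|\le e^{-z^2/C}.$$
It follows that
$$\|\hat G^j\hat G_*-\hat Q'_n\|_\infty\le T^{o(1)}S^{-\alpha}\sup_{z\ge0}\,(jz^3+z)e^{-jz^2/C}\le T^{o(1)}S^{-\alpha}j^{-1/2}\le\tfrac14n^{-\alpha}.\tag{4.11}$$

Apply (C1) to the real and imaginary parts of the Fourier transforms, on a grid of frequencies with mesh $T^{-3}$. These variables are bounded, so their medians may be replaced by their means. Use Step 1 to reduce the age of each $P_i$ to $S$. A union bound then shows that, with probability greater than $1/2$, the event $\mathcal G$ holds and
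$$\sup_{i,x,\omega}|\hat P_i(x,\omega)-\hat G(\omega)|+\sup_{x,\omega}|\hat P_*(x,\omega)-\hat G_*(\omega)|\le T^{-0.85\gamma}.$$
These errors add under composition, so $|\hat P-\hat G^j\hat G_*|\le T^{-1.5\alpha}$ on that event. By (4.11), the median of the left side of (E2) is at most $\frac12n^{-\alpha}$.

For (E3), we estimate on $\mathcal G$:
$$\begin{aligned}\|P-Q'_n\|&\le\|P_*-Q_{n'}\|+\sum_{i=1}^j\|(P_i-Q_S)Q_{n'}\|+\|Q_S^jQ_{n'}-Q'_n\|\\&\le\theta^k+2\lambda S^{-0.9\gamma}+jT^{o(1)}S^{-\alpha}\le\theta^k+T^{-0.7\alpha}.\end{aligned}$$
Here we used Step 1, Lemma 3.5(c) and (4.10). The median of the left side of (E3) obeys the same bound.

By (C1), each of (E2) and (E3) holds for our fixed $s$ with probability at least $1-T^{-2M}$. Step 4 gave the same for (E1). A union bound over $s$ proves (4.2) at index $k+1$. All requirements on $M$, $K$ and $T_0$ were independent of $k$ and $\beta$, so the induction is complete. ∎

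### 4.2 Proof of flatness and of the local limit theorem

We return to the non-periodic noise. By (4.1), the parameters converge to limits $(v,c,A)$, with
$$n|v_n-v|+\sqrt n\,|c_n-c|+|A_n-A|\le2n^{-\alpha/2}.\tag{4.12}$$
Sum (E1) over dyadic scales. With probability at least $1-Cn^{-M}$, for all $s\ge n$, the difference $h_{-s}(0,0)-h_{-n}(0,0)$ is within $Cn^{-\gamma}$ of a deterministic constant.

Consider a kernel $P=P^s_{r+n,r}$ of large length $n$ and arbitrary age. Combine the last observation with (E2), (E3) and the local form of (2.3). Outside an event of probability $n^{d+3-\delta M}$, the subkernels of $P$ satisfy (3.4) with $T=n$, at all points within distance $12n$ of a given point. Lemma 3.5 then applies. On the exceptional event we use only that $0\le P\le1$ and that $P$ has range $n$. For large $M$, this event contributes less than the stated error in each estimate below.

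*Proof of (i).* Lemma 3.5(b) gives $\mathbf E\max_yP(x,y)\le C(1+n)^{-5/4}$. By (2.1) and Proposition 3.1,
$$\operatorname{Var}h(t,x)\le C\beta^2\sum_{n\ge0}(1+n)^{-5/4}.$$
By (4.4), $\|h(n,0)\|_{L^4}\le Cn^2$. With (E1) and (4.12), this gives, for $n\le s\le2n$,
$$\|h_{-s}(0,0)-h_{-n}(0,0)-v(s-n)\|_{L^2}\le Cn^{-\alpha/2}.$$
Dyadic summation proves convergence in $L^2$. Almost sure convergence follows in the same way from (E1) and the Borel–Cantelli lemma. The limit is stationary because its construction commutes with translations. ∎

*Proof of (ii).* Put $m_n^s(r,y)=\sum_xP^s_{r+n,r}(x,y)$. By spatial stationarity, its mean is $1$. Use Lemma 3.5(e) for the $n^{d/2+o(1)}$ points $x$ with $|y-x-nc_n|\le\sqrt n(\log n)^2$, and (a) for the others. For $n^{1-2b}\le n'\le n^{1-b}$, we obtain
$$\sum_x\big\|P(x,y)-m^s_{n'}(r,y)Q_n(y-x)\big\|_{L^q}\le Cn^{-\kappa}.$$
In particular, $\|m^s_n-m^s_{n'}\|_{L^q}\le Cn^{-\kappa}$.

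Every interval $[\ell,2\ell]$ with $\ell$ large is contained in one of these ranges for $n'$. Thus $m^s_\ell$ converges to a limit $m^s$, and, uniformly in the age,
$$\|m^s_\ell-m^s\|_{L^q}\le C\ell^{-\kappa},\qquad\|m^s\|_{L^q}\le C.\tag{4.13}$$
By (4.12), we may replace $Q_n$ by $Q_n^{c,A}$. This gives, for all $n\ge0$,
$$\sum_x\big\|P^s_{r+n,r}(x,y)-m^s(r,y)Q_n^{c,A}(y-x)\big\|_{L^q}\le C(1+n)^{-\kappa},\tag{4.14}$$
which implies (ii). ∎

For fixed $\ell$, the variable $m^s_\ell(r,y)$ is a bounded continuous function of finitely many spatial increments of $h_s$. By (i) and (4.13), $m^s(r,y)$ therefore converges in $L^2$, as $s\to-\infty$, to a space-time stationary field $m(r,y)$ with mean one.

### 4.3 Proof of the convergence

Fix a Schwartz function $\varphi$. For $t=\tau N^2$ with $\tau$ bounded, define the deterministic weights
$$\Phi_N^t(r,y)=\mathbf 1_{\{1\le r\le t\}}N^{-1-d/2}\sum_x\varphi\Big(\frac{x+ct}N\Big)Q^{c,A}_{t-r}(y-x).$$
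The norms in (4.14) depend on $x$ and $y$ only through $y-x$. By (2.1) and the inequalities of Minkowski and Young,
$$\big\|D\mathcal H_N(\tau,\varphi)-\beta m^0\Phi_N^t\big\|^2_{L^q(\Omega;\ell^2)}\le CN^{-2}\sum_{n\le t}(1+n)^{-2\kappa}\le CN^{-4\kappa}.\tag{4.15}$$
A Riemann sum approximation gives, for $1\le r\le t$,
$$\sum_y\Big|\Phi^t_N(r,y)-N^{-1-d/2}(\Gamma_{\tau-r/N^2}*\varphi)\Big(\frac{y+cr}N\Big)\Big|^2\le CN^{-4}.\tag{4.16}$$

**Finite-dimensional distributions.** Let $F_N$ be a fixed linear combination of variables $\mathcal H_N(\lfloor\tau_iN^2\rfloor/N^2,\varphi_i)$, and let $\Phi_N$ be the same combination of the weights. By (4.16), $\Phi_N$ satisfies the hypotheses of Lemma A.1. The limit $\Sigma$ of $\|\Phi_N\|_2^2$ is the variance of the same combination for a field with covariance
$$\int_0^{\tau_i\wedge\tau_j}\langle\Gamma_{\tau_i-u}*\varphi_i,\Gamma_{\tau_j-u}*\varphi_j\rangle\,du.$$
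This is the covariance of $\mathcal U/\sigma$.

Each time slice contributes at most $CN^{-2}$ to $\|\Phi_N\|_2^2$, and $\|m^0(r,0)-m(r,0)\|_{L^2}\to0$ as $r\to\infty$. Hence (3.2) and (4.15) give
$$\|F_N-\beta\mathcal R(m\Phi_N)\|_{L^2}\to0.$$

For $z\in\mathbb Z^{d+1}$, let $m^{[\ell]}(z)$ be the conditional expectation of $m(z)$ given the noise within distance $\ell$ of $z$. Then $\eta_\ell:=\|m^{[\ell]}(0)-m(0)\|_{L^2}$ tends to zero. Define
$$\Xi_\ell(z)=\mathcal R\big(m^{[\ell]}(z)\mathbf 1_{\{z\}}\big).$$
This field is centred, stationary and square integrable, and $\Xi_\ell(z)$ depends only on the noise within distance $\ell$ of $z$. Since $\mathcal R$ is a contraction,
$$\limsup_{N\to\infty}\Big\|F_N-\beta\sum_z\Phi_N(z)\Xi_\ell(z)\Big\|_{L^2}\le\beta\eta_\ell\sqrt\Sigma.\tag{4.17}$$

By Lemma A.1, $\sum_z\Phi_N(z)\Xi_\ell(z)$ converges to a centred Gaussian variable with variance $\sigma_\ell^2\Sigma$, where $\sigma_\ell^2=\sum_z\mathbf E[\Xi_\ell(0)\Xi_\ell(z)]$. The contraction property and the convergence of variances give $|\sigma_\ell-\sigma_{\ell'}|\le\eta_\ell+\eta_{\ell'}$. The first chaos of $\Xi_\ell(z)$ is $\xi(z)$, because $\mathbf Em=1$, so $\sigma_\ell\ge1$.

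Set $\sigma=\beta\lim_\ell\sigma_\ell\ge\beta$. Letting $\ell\to\infty$ in (4.17) shows that $F_N$ converges to a centred Gaussian variable with variance $\sigma^2\Sigma$.

**Tightness.** By (4.16), $\|\Phi_N^t-\Phi_N^{t'}\|_2^2\le C|t-t'|/N^2$. For distinct grid times $\tau,\tau'$ in a bounded interval, Proposition 3.1, (4.13) and (4.15) give
$$\|\mathcal H_N(\tau,\varphi)-\mathcal H_N(\tau',\varphi)\|_{L^q}\le C|\tau-\tau'|^{1/2}+CN^{-2\kappa}\le C|\tau-\tau'|^\kappa.$$
The bound $C|\tau-\tau'|^\kappa$ extends to all times by linear interpolation. Since $q\kappa=2$, Kolmogorov's criterion shows that $\mathcal H_N(\cdot,\varphi)$ is tight. By Mitoma's theorem [17], tightness for every $\varphi$ implies tightness in $C([0,\infty),\mathcal S'(\mathbb R^d))$. This completes the proof of Theorem 1.1. ∎

## Appendix A. Central limit theorem for finite-range stationary fields

We include the form of this classical result that we need.

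**Lemma A.1.** *Let $\Xi$ be a centred, stationary, square-integrable field on $\mathbb Z^{d+1}$ with finite range of dependence. Suppose that $\|\Phi_N\|_2^2\to\Sigma$, that $\|\Phi_N\|_\infty\to0$, and that $\|\Phi_N(\cdot+z)-\Phi_N\|_2\to0$ for each $z$. Then $\sum_z\Phi_N(z)\Xi(z)$ converges in law to a centred Gaussian variable with variance $\Sigma\sum_z\mathbf E[\Xi(0)\Xi(z)]$, and the variances converge.*

*Proof.* The variance equals $\sum_z\mathbf E[\Xi(0)\Xi(z)]\langle\Phi_N,\Phi_N(\cdot+z)\rangle$, which has the stated limit.

Place cubes of side $R$ periodically, separated by corridors of a fixed width larger than the range of dependence. By the last hypothesis, the corridors carry an asymptotic proportion $O(1/R)$ of $\|\Phi_N\|_2^2$. The sum over them thus has limiting variance $O(1/R)$.

The sums over the cubes $\mathcal C$ are independent and are bounded by $\|\Phi_N\mathbf 1_{\mathcal C}\|_2(\sum_{\mathcal C}\Xi^2)^{1/2}$. The first factors tend to zero uniformly, and their squares have bounded sum. The second factors are identically distributed and square integrable. So Lindeberg's condition holds. Let $N\to\infty$ and then $R\to\infty$. ∎

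## Appendix B. Deterministic estimates on Markov chains

We prove Lemma 3.5. Let $P$ have length $n\in[T^\delta,T]$. Fourier inversion, (3.4) and Plancherel's identity give
$$\|(P-Q_n)(\psi_1*\psi_2)\|_\infty\le2n^{-\alpha}\|\psi_1\|_2\|\psi_2\|_2.\tag{B.1}$$
The indicator of a ball $\mathcal B_\rho$ of radius $\rho\ge1$ is at most the indicator of the doubled ball, averaged over translations of size at most $\rho$. Hence
$$P(x,\mathcal B_\rho)\le C(\rho^dn^{-d/2}+n^{-\alpha}).\tag{B.2}$$

*Proof of (a).* Start the chain $X$ at any point and time, and put $Y_j=X_j-X_0-jc_n$. There is a constant $R$ such that $\mathbb P(|Y_j|>R\sqrt n)\le1/3$ for all $j\le n$. For $j\le\sqrt n$ this follows from the bounded step size. For larger $j$, (3.4) shows that the law of $X_j-X_0$ gives every set a mass within $1/4$ of its $Q_j$-mass, and we use admissibility.

By the strong Markov property, $|Y|$ exceeds $2R\sqrt n$ before the end of the kernel's time interval with probability at most $\frac{1/3}{2/3}=\frac12$. Restarting at successive exit times gives
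$$\mathbb P\Big(\max_{j\le n}|Y_j|>i(2R\sqrt n+2)\Big)\le2^{-i}.\qquad∎$$

*Proof of (b).* Let $\Lambda(n)$ be the supremum of the entries of the kernels of length $n$. It is non-increasing, so we may assume $n\le T$. The claim is trivial for $n\le T^{3\delta}$.

Otherwise, split the kernel into its first $n-n'$ steps and its last $n'=\lceil n^{1-\alpha/d}\rceil$ steps. By (a), up to a negligible error, a path ending at $y$ lies in a prescribed ball of radius $\sqrt{n'}(\log T)^2$ at the splitting time. By (B.2),
$$\Lambda(n)\le T^{o(1)}(n'/n)^{d/2}\Lambda(n')+\text{negligible}.$$
After a bounded number of iterations the length is at most $T^{3\delta}$. Thus $\Lambda(n)\le T^{3d\delta/2+o(1)}n^{-d/2}$. ∎

*Proof of (c).* Fix $x$ and $|\psi|\le1$. By (a), when computing $(P-Q_n)Q_{n'}\psi(x)$ we may restrict $\psi$ to a ball of radius $2\sqrt{n'}(\log T)^2$, with negligible error. Then $\|Q_{n'}\|_2\|\psi\|_2\le T^{o(1)}$, and (B.1) applies. ∎

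*Proof of (d).* We first show that, for $T^{1/3}\le n\le T$,
$$\|P(x,\cdot)-P(x',\cdot)\|_1\le T^{o(1)}\big(|x-x'|n^{-1/2}+n^{-\alpha}\big).\tag{B.3}$$
Let $j=\lceil(\log T)^2\rceil$. Right multiplication by a Markov kernel contracts $\ell^1$, so it suffices to treat a product $P_1\cdots P_j$ of kernels of length $\lfloor n/j\rfloor$. Put $Q=Q_{\lfloor n/j\rfloor}$ and $\Delta_i=P_i-Q$, so that $\|\Delta_i\|\le1/2$. Then
$$P_1\cdots P_j=\Delta_1\cdots\Delta_j+\sum_{i=1}^jP_1\cdots P_{i-1}Q\,\Delta_{i+1}\cdots\Delta_j.$$
The first term is negligible. By (c) and telescoping, $\|P_1\cdots P_{i-1}Q-Q^i\|\le T^{o(1)}n^{-\alpha}$. The product therefore equals $QR$ for a kernel with $\|R\|\le2$, up to an error of norm $T^{o(1)}n^{-\alpha}$. The smoothness of $Q$ gives (B.3).

Now let $n_i=\lfloor T^{1/2+i\alpha}\rfloor$ for $0\le i\le450$. Let $\varrho_i$ be the image of $\mathbf 1_{\{x\}}-\mathbf 1_{\{x'\}}$ after $n_1+\dots+n_i$ steps. This signed measure has total mass zero. By (a), up to a negligible error, it is supported in a set of diameter $T^{o(1)}\sqrt{n_i}$. So (B.3) gives
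$$\|\varrho_i\|_1\le T^{-\alpha/2+o(1)}\|\varrho_{i-1}\|_1+\text{negligible}.$$
Hence $\|\varrho_{450}\|_1\le T^{-0.225+o(1)}$, and fewer than $T^{0.96}$ steps have been used. ∎

*Proof of (e).* Let $\psi=P_{r+n',r}(\cdot,y)$ and $P'=P_{r+n,r+n'}$, so that $P(\cdot,y)=P'\psi$. Recall that $2d\delta=b/8$. By (a), $\psi$ is negligible outside the ball $\mathcal B$ with centre $y-n'c_{n'}$ and radius $\sqrt{n'}(\log T)^2$. With (b), this gives
$$\|\psi\|_1\le T^{b/8+o(1)},\qquad\|\psi\|_2\le T^{b/8+o(1)}(n')^{-d/4}.$$

Let $\bar\psi$ be the average of $\psi$ over balls of radius $\rho=T^{-b}\sqrt{n'}$. Split $P_{r+n',r}$ into two halves, and apply (B.3) to the first and (b) to the second. This gives
$$\|\psi-\bar\psi\|_\infty\le T^{-7b/8+o(1)}(n')^{-d/2}.$$
Both functions are negligible outside the doubled ball $2\mathcal B$, and $P'(x,2\mathcal B)\le T^{o(1)}(n'/T)^{d/2}$ by (B.2). Therefore
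$$|P'(\psi-\bar\psi)|\le T^{-d/2-7b/8+o(1)}.$$
Next, (B.1) and $bd=\alpha/4$ give
$$|(P'-Q_{n-n'})\bar\psi|\le CT^{-\alpha}\|\psi\|_2\,\rho^{-d/2}\le T^{-d/2-5\alpha/8+b/8+o(1)}.$$
Finally, admissibility gives $|Q_{n-n'}(z-x)-Q_n(y-x)|\le T^{-d/2-b/2+o(1)}$ for $z\in2\mathcal B$. Since averaging preserves mass,
$$\big|Q_{n-n'}\bar\psi(x)-\|\psi\|_1Q_n(y-x)\big|\le T^{-d/2-3b/8+o(1)}.$$
Adding the last three errors proves (e).

Every kernel used above, including $Q_n$, moves at speed at most one. This gives the locality statement in the lemma. ∎
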